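# Flat and proper Hitchin fibrations over the moduli of stable curves, for every reductive group

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every connected reductive group $G$ we extend the stack of $G$-Higgs bundles over $\overline{\mathcal M}_{g,n}$ so that the Hitchin map is flat and complete, and the symplectic form extends to a relative log-symplectic form. A semistable open substack has a good moduli space that is flat and proper over the Hitchin base. We also obtain a flat and proper extension of the moduli space of semistable $G$-bundles, as the good moduli space of a smooth stack.

## 1. Introduction

Let $k$ be algebraically closed of characteristic zero. Let $G$ be a connected reductive group, with maximal torus and Borel subgroup $T\subset B$. Assume $2g-2+n>0$ and put $\overline{\mathcal M}=\overline{\mathcal M}_{g,n}$.

On a stable pointed curve $C$ write $L=\omega_C(\sum p_i)$. Higgs fields are sections of $\operatorname{ad}E\otimes L$. Choose homogeneous free generators $f_i$ of $k[\mathfrak g]^G$. The Hitchin base $\mathcal B\to\overline{\mathcal M}$ is the vector bundle with fibre $\bigoplus_i H^0(C,L^{\deg f_i})$. A morphism is *complete* if it satisfies the existence part of the valuative criterion, allowing extensions of the valuation ring.

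### Previous results

Ben-Bassat, Das and Pantev [BDP], building on [BBN, Da], treat $GL_N$. They construct a relative $0$-shifted log-symplectic form over $\overline{\mathcal M}_g$. They prove that the Hitchin map is flat and complete for a one-parameter degeneration to an irreducible curve with one node.

The strongest result I know for Higgs bundles is due to Donagi and Fernandez Herrero [DH]. For $GL_N$ they construct moduli spaces over all of $\overline{\mathcal M}_{g,n}$ with flat and proper Hitchin map. They pose the extension to other reductive groups as an open problem, already at the level of stacks, and note that a good notion of Gieseker $G$-bundle is missing.

For bundles without Higgs field, the following is known for other groups.

* Solis [So] and Balaji [Ba] treat simple simply connected groups over a one-parameter, one-nodal degeneration.
* Singular principal bundles give compact moduli spaces over $\overline{M}_g$ [Sc1, Mu, MS], without a general flatness theorem.
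* Conformal blocks give compactifications in types A and C [BG, Wi].
* A flat proper good moduli space for $SL_N$ is announced in [HHIS].

### Results

Put $\delta=(g-1)\dim G+n\dim G/B$. In §2 we define stacks
$$\mathcal H\to\mathcal X\to\mathfrak M\to\overline{\mathcal M}.$$
They classify *Gieseker $G$-Higgs bundles*, *Gieseker $G$-bundles*, and the underlying curves. There is a Hitchin map $h:\mathcal H\to\mathcal B$.

**Theorem A.**

1. The stack $\mathfrak M$ is smooth and of finite type, and is flat and log étale over $\overline{\mathcal M}$. The map $\mathcal X\to\mathfrak M$ is smooth. The usual stacks of $G$-bundles and $G$-Higgs bundles on stable curves are open in $\mathcal X$ and $\mathcal H$, and agree with them over $\mathcal M_{g,n}$.
2. The map $h$ is surjective and flat. Its fibres are local complete intersections of pure dimension $\delta$.
3. The map $h$ is complete.
4. If $n=0$, the natural derived enhancement of $\mathcal H$ has an exact $0$-shifted log-symplectic form relative to $\overline{\mathcal M}$, extending Hitchin's form. The nilpotent cone is Lagrangian in every fibre over $\mathfrak M$. If $n>0$, such a form exists on the $G^n$-torsor of framings at the marked points, and the residues give the moment map.

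Since $\mathcal X$ is smooth and smooth curves are dense in it, the decomposition by topological type $d\in\pi_1(G)$ extends to decompositions $\mathcal X=\coprod\mathcal X_d$ and $\mathcal H=\coprod\mathcal H_d$.

**Theorem B.** For every $d$ there is an open substack $\mathcal H_d^{ss}\subset\mathcal H_d$, equal over $\mathcal M_{g,n}$ to the usual semistable locus, with the following properties.

1. It has a good moduli space $M_d$ relative to $\mathcal B$, and the Hitchin map $M_d\to\mathcal B$ is **flat and proper**.
2. The smooth stack $\mathcal X\cap\mathcal H_d^{ss}$, where the Higgs field vanishes, has a relative good moduli space that is flat and proper over $\overline{\mathcal M}$.

Thus the main conclusions of [BDP], and the flat proper Hitchin fibration of [DH], hold for all reductive groups and all stable pointed curves.

The construction depends on auxiliary choices, chiefly a faithful representation. For $GL_N$ it gives a model different from Gieseker's. The moduli spaces are relative algebraic spaces. We do not claim projectivity, and we do not treat fixed residue orbits.

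### Method

Gieseker's construction replaces a node by a chain of rational curves. For general $G$, the nodes of such a chain should be indexed by the vertices of a simplex in an apartment; this idea comes from [So, MT]. A chain orders those vertices, and in general no ordering is compatible with both the Weyl group and the exchange of the two branches. We use instead a torus quotient stack that contains the chains for all orderings at once.

We then map $\mathcal X$ to Schmitt's stack of singular principal bundles, show that this map is projective up to finite stabilizers, and impose stability in two steps, as [Sc2, DH] do for $GL_N$.

**Conventions.** A *trait* is a complete discrete valuation $k$-algebra $R$ with algebraically closed residue field. Its fraction field is $K$ and its uniformizer is $\varpi$. Every discrete valuation $k$-algebra is dominated by a trait. A sheaf on a family of curves is *relatively torsion-free* if it is coherent, flat over the base, and torsion-free on fibres.

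We use Steinberg's theorem [St]: torsors under connected linear groups are trivial over the function field of a curve over an algebraically closed field of characteristic zero. We also use formal gluing along the nodes [SP, Tag 05E5].

## 2. Gieseker $G$-bundles

### 2.1. A triangulation

Fix a faithful representation $V$ having a trivial line as a summand, and put $W=\operatorname{End}V$. Then $G\subset SL(W)$, and both $V$ and $\mathfrak g$ are summands of $W$. Let $\Phi$ be the set of weights of $W$. Put
$$\Lambda=X_*(T),\qquad \Gamma=\Lambda\rtimes N(T)/T.$$

The *walls* $\xi=N$, for $0\ne\xi\in\Phi$ and $N\in\mathbb Z$, cut $\Lambda_{\mathbb R}$ into bounded, relatively open *cells*. A *simplex* will mean a closed simplex of the barycentric subdivision.

Let $I$ be the finite set of orbits of vertices under the group generated by $\Gamma$ and $-1$. Let $m_i$ be the order in $\Lambda_{\mathbb Q}/\Lambda$ of a vertex in the orbit $i$. The vertices of a simplex are barycentres of cells of different dimensions, so they lie in different orbits. We therefore write a simplex as $\sigma=(v_j)_{j\in J}$ with $J\subset I$.

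For $\xi\in\Phi$ there are two possibilities. Either $\xi$ is a constant integer on $\sigma$, and we call it *integral on $\sigma$*, or its fractional part $\{\xi\}$ is an affine function $\sigma^\circ\to(0,1)$. In the second case we extend $\{\xi\}$ affinely to $\sigma$.

Fix a function $\psi$ on $\Lambda_{\mathbb R}$ that is invariant under $\Gamma$ and $-1$, affine on simplices, integral on vertices, and satisfies:

> **(C)** For every cell $c$ and simplex $\sigma\subset\bar c$, there is a rational affine function $\ell\le\psi$ on $\bar c$, with equality exactly on $\sigma$.

Such a function exists because barycentric subdivision is a sequence of stellar subdivisions in decreasing order of dimension. Explicitly, give the barycentres of $j$-cells the value $-\varepsilon^{\dim T-j}$ for $j>0$ and the value $0$ for $j=0$, with $\varepsilon>0$ small and rational. Then clear denominators.

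### 2.2. The curves

Let $\Theta=[\mathbb A^1/\mathbb G_m]$, and consider
$$\Theta^I\to\Theta,\qquad (s_i)\mapsto\prod s_i^{m_i}.$$
This map is flat, a local complete intersection of relative dimension zero, and an isomorphism over the open point. It is log étale for the toric log structures, since both stacks have zero log cotangent complex.

For a smooth scheme $X$ with a simple normal crossing divisor having $r$ components, put $X^\sharp=X\times_{\Theta^r}(\Theta^I)^r$. Discarding an empty component or splitting a disconnected one does not change $X^\sharp$. The construction therefore commutes with étale base change. As for root stacks [MO], it descends to smooth Deligne–Mumford stacks with normal crossing divisors.

Apply this to the boundaries of $\overline{\mathcal M}$ and of its universal curve $\overline{\mathcal C}$:
$$\mathfrak M=\overline{\mathcal M}^{\,\sharp},\qquad \mathfrak C=\overline{\mathcal C}^{\,\sharp}.$$
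Locally, a boundary branch $t=0$ of $\overline{\mathcal M}$ pulls back to one branch, or to two branches with $t=xy$. In the second case, factorizations of $x$ and $y$ multiply to a factorization of $t$. This defines $\mathfrak C\to\mathfrak M$. The stack $\mathfrak M$ has affine diagonal and the properties listed in Theorem A(1).

A point of $\mathfrak M(S)$ gives a stable curve $C/S$ and a map $\pi:\mathcal C\to C$ that is an isomorphism away from the nodes. To describe it at a node, let $S=\operatorname{Spec}A$, where $A$ is a complete noetherian local $k$-algebra with algebraically closed residue field. We call this the *local setting*.

The completed local ring of the node is $O=A[[x,y]]/(xy-t)$. Let $J\ne\emptyset$ be the set of $i$ for which $s_i$ is not a unit. We may normalize the other $s_i$ to be $1$, so that $t=\prod_{j\in J}s_j^{m_j}$. Put
$$H_J=\ker\Big(\mathbb G_m^J\to\mathbb G_m,\ (h_j)\mapsto\prod h_j^{m_j}\Big).$$
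Then $\mathcal N=\mathcal C\times_C\operatorname{Spec}O$ is the base change to $O$ of
$$\big[\operatorname{Spec}\big(A[x_j,y_j]_{j\in J}/(x_jy_j-s_j)\big)\,/\,H_J\big],\qquad x=\prod x_j^{m_j},\quad y=\prod y_j^{m_j}.$$
The action is $x_j\mapsto h_jx_j$, $y_j\mapsto h_j^{-1}y_j$.

The displayed algebra has an $A$-basis consisting of one monomial in each degree in $\mathbb Z^J$. Its ring of invariants is $A[x,y]/(xy-t)$. So $\mathcal C/S$ is flat and $\pi$ is a good moduli space morphism. In particular, $\pi_*$ is exact and commutes with base change.

### 2.3. The bundles

A simplex $\sigma=(v_j)_{j\in J}$ defines a homomorphism
$$\lambda_\sigma:H_J\to T,\qquad (h_j)\mapsto\prod_j(m_jv_j)(h_j),$$
and hence a $G$-bundle $E_\sigma$ on $\mathcal N$.

Two such homomorphisms are equal exactly when the simplices differ by a translation in $\Lambda$. They are therefore $G$-conjugate exactly when the simplices are $\Gamma$-conjugate. Exchanging the branches replaces $\sigma$ by $-\sigma$, so the following definition does not depend on an ordering of the branches.

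**Definition.** A $G$-bundle $E$ on $\mathcal C$ is *Gieseker* if, at the closed point over each node of each geometric fibre, its isotropy homomorphism $H_J\to G$ is conjugate to $\lambda_\sigma$ for a simplex with index set $J$. The $\Gamma$-orbit of $\sigma$ is its *type* at that node.

Let $\mathcal X$ be the stack of pairs $(\mathcal C,E)$ with $E$ Gieseker. Let $\mathcal H$ classify in addition a section $\phi$ of $\operatorname{ad}E\otimes\pi^*L$. Since $\pi_*\mathcal O_{\mathcal C}=\mathcal O_C$, the invariants $f_i(\phi)$ define $h:\mathcal H\to\mathcal B$.

For $\alpha,\beta\in\mathfrak m_A$ with $\alpha\beta=t$, define an $O$-module by
$$M(\alpha,\beta)=A[[x]]e_+\oplus A[[y]]e_-,\qquad ye_+=\alpha e_-,\quad xe_-=\beta e_+.$$
For an affine function $\ell$ write $s^\ell=\prod_j s_j^{m_j\ell(v_j)}$, and define $x^\ell$ and $y^\ell$ in the same way.

**Lemma 2.1.** In the local setting:

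(a) A bundle on $\mathcal N$ of type $\sigma$ at the closed point is isomorphic to $E_\sigma$.

(b) For $\xi\in\Phi$, let $M_\xi$ be the module of sections of the line bundle defined by $\xi\circ\lambda_\sigma$. If $\xi$ is integral on $\sigma$, then $M_\xi=O$. Otherwise, with $\ell=\{\xi\}$,
$$M_\xi=M(s^\ell,s^{1-\ell}),\qquad e_+=x^\ell,\quad e_-=y^{1-\ell}.$$

*Proof.* (a) The scheme of isomorphisms is smooth and affine over $\mathcal N$, and has a section over the closed point. Let $\mathfrak n=(\mathfrak m_A,x_j,y_j)$. Since $H_J$ is linearly reductive, the section lifts equivariantly modulo every power of $\mathfrak n$. Each weight space of the coordinate ring is finite over $O$, and by Chevalley's lemma its $\mathfrak n$-adic and $\mathfrak m_O$-adic topologies agree. So the lifts converge.

(b) The relevant monomials have degrees $(m_j(\xi(v_j)+N))_j$, with $N\in\mathbb Z$. In the nonintegral case they are $x^\ell x^N$ and $y^{1-\ell}y^N$ for $N\ge0$. The relations follow from $x_jy_j=s_j$. ∎

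**Proposition 2.2.** The stack $\mathcal X$ is algebraic with affine diagonal, and is smooth over $\mathfrak M$ of relative dimension $(g-1)\dim G$. For a Gieseker bundle, $\pi_*E(W)$ is relatively torsion-free. A nondegenerate invariant form on $\mathfrak g$ makes $\pi_*\operatorname{ad}E$ self-dual on every fibre.

*Proof.* We use the mapping stack theorem [HP, Theorem 5.1.1 and §4]. If a flat finite type stack over $S$ has affine diagonal and a good moduli space proper over $S$, its stack of $G$-bundles is algebraic, locally of finite type, and has affine diagonal. For $\mathcal C/S$ this stack is smooth, because
$$H^2(\mathcal C,\operatorname{ad}E)=H^2(C,\pi_*\operatorname{ad}E)=0.$$

Homomorphisms from diagonalizable groups are rigid, so the isotropy class is locally constant wherever $J$ is constant. Hence the Gieseker condition is constructible. Under generization, $J$ shrinks to a subset $J'$. By Lemma 2.1(a), the new isotropy is $\lambda_\sigma|_{H_{J'}}$, which corresponds to a face of $\sigma$. So the condition is open. The relative dimension can be computed on smooth curves.

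On a geometric fibre over a field $\kappa$, the module $M_\xi$ is either free or $\kappa[[x]]\oplus\kappa[[y]]$. It is thus torsion-free. In the second case, the product $M_\xi\times M_{-\xi}\to O$ pairs the generators on the two branches to $x$ and $y$. This pairing is perfect, because the dual of the normalization is the conductor $(x,y)$. ∎

The origin is a vertex, and its orbit $o$ has $m_o=1$. The open locus of $\mathfrak M$ where every $J$ equals $\{o\}$ is a copy of $\overline{\mathcal M}$. There $\mathcal C=C$ and every bundle is Gieseker. This finishes the proof of Theorem A(1).

### 2.4. Comparison with twisted curves

Let $(a_i)\in\mathbb N^I$ have support $J\neq\emptyset$, and put $b=\sum m_ia_i$. The $b$-th power map of $\Theta$ factors through $\Theta^I$ by $\varpi\mapsto(\varpi^{a_i})$.

On an étale chart of $\overline{\mathcal M}$, choose such a tuple for each boundary branch $t_e=0$. Apply the factorization to the branches of the chart and of its universal curve. A scheme $S$ over the chart, with roots $\varpi_e^{b_e}=t_e$, then acquires a curve $\mathcal C\in\mathfrak M(S)$, a twisted nodal curve $\pi':\mathcal C'\to C$, and a $C$-morphism
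$$\iota:\mathcal C'\to\mathcal C.$$

In the local setting, $\mathcal C'$ is $[\operatorname{Spec}(A[[u,w]]/(uw-\varpi))/\mu_b]$, and $\iota$ is given by $x_j=u^{a_j}$, $y_j=w^{a_j}$. The isotropy of $\iota^*E_\sigma$ is the restriction to $\mu_b$ of the cocharacter $bp$, where
$$p=\sum_{j\in J}\frac{m_ja_j}{b}\,v_j\in\sigma^\circ.\tag{1}$$

**Lemma 2.3.** In the local setting, $\iota^*$ is bijective on sections of $E_\sigma(W)$ and on automorphisms of $E_\sigma$.

*Proof.* A weight $\xi\in\Phi$ is integral on $\sigma$ if and only if $\xi(p)\in\mathbb Z$. In that case both modules of sections are $O$. Otherwise $\iota^*$ sends $e_+$ to $u^{b\ell(p)}$ and $e_-$ to $w^{b-b\ell(p)}$. The corresponding weight space on the twisted curve is exactly
$$A[[x]]u^{b\ell(p)}\oplus A[[y]]w^{b-b\ell(p)}.$$
This proves the first claim. Since $W=\operatorname{End}V$, it also proves injectivity on automorphisms.

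The same comparison of weights shows that $H_J$ and $\mu_b$ have the same centralizer in $GL(V)$, hence in $G$. So an automorphism of $\iota^*E_\sigma$, after multiplication by a constant automorphism of $E_\sigma$, is the identity at the closed point. Its logarithm is a section of the adjoint bundle vanishing at that point. By the first claim, it comes from such a section on $\mathcal N$. The exponential of that section converges $\mathfrak n$-adically and is the required automorphism. ∎

Now take $\varpi_e=0$ and $a_{e,i}\in\{0,1\}$ on the strata of finitely many charts, ignoring branches that miss the stratum. This gives finitely many finite type schemes $S\to\mathfrak M$ covering all geometric points. After finite étale covers, the nodes and their branches are labelled over each $S$. Call these the *standard families*.

**Corollary 2.4.** Over a standard family, $\mathcal X_S$ is a finite disjoint union of substacks of constant type. On each of them, $\iota^*$ is an open immersion into $\operatorname{Bun}_G(\mathcal C'/S)$, and $\pi_*E(W)=\pi'_*\iota^*E(W)$.

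*Proof.* The last identity follows from Lemmas 2.1 and 2.3. It identifies the tangent complexes of two smooth $S$-stacks, so $\iota^*$ is étale. The same lemmas and formal gluing show that $\iota^*$ is fully faithful on geometric points of a fixed type. ∎

## 3. Flatness and the symplectic form

The next lemma adapts the isotropy argument of Faltings and Ginzburg [F1, Gi]. Nilpotent cones on twisted curves also appear in [NY].

**Lemma 3.1.** Let $\mathcal C'$ be a twisted nodal curve of genus $g$ over $k$, with $n$ untwisted marked points. Let $\mathrm{Par}$ be the stack of $G$-bundles with a Borel reduction at each marked point. The nilpotent cone in $T^*\mathrm{Par}$ is isotropic. Consequently, the stack of nilpotent Higgs bundles on $\mathcal C'$ has dimension at most $\delta$.

*Proof.* The stack $\mathrm{Par}$ is smooth, and deforming to a smooth curve shows that its dimension is $\delta$. Its cotangent vectors are the Higgs fields whose residues lie in the nilradicals of the marked Borel subalgebras.

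Take a smooth chart $U\to\mathrm{Par}$ and an integral subvariety $Z\subset T^*U$ of the pulled-back nilpotent cone. We show that the Liouville form vanishes generically on $Z$. Put $F=\overline{k(Z)}$, let $(E,\phi)$ be the corresponding object on $\mathcal C'_F$, and let $\partial$ be a $k$-derivation of $F$. The value of the Liouville form on $\partial$ is the Serre pairing of $\phi$ with the Kodaira–Spencer class of $\partial$.

By Steinberg's theorem and Jacobson–Morozov, $E$ has a Borel reduction at each generic point with $\phi$ in the nilradical. These reductions extend over the normalization of $\mathcal C'_F$.

We claim that $E$, together with these reductions and the marked flags, is étale locally on the coarse curve isomorphic to data defined over $k$.

* At an unmarked smooth point this is clear.
* At a marked point it follows from the Bruhat decomposition.
* At a node we have two Borel subgroups $B_\pm$ of the automorphism group of the fibre. Both contain the image of $\mu_b$. This image lies in a maximal torus of the connected solvable group $B_+\cap B_-$, which is also maximal in $G$. Trivialize the fibre so that this torus is $T$. On each branch, extend the trivialization equivariantly inside the $B_\pm$-reduction. The two extensions agree at the node, so they glue.

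These local isomorphisms give local lifts of $\partial$ to $E$ that preserve the reductions and flags. Their differences represent the Kodaira–Spencer class and lie generically in the chosen Borel subalgebras. They therefore pair to zero with $\phi$. This proves isotropy.

Hence the cone has dimension at most $\delta$. Every nilpotent residue lies in the nilradical of some Borel subalgebra. So the cone maps representably onto the stack of nilpotent Higgs bundles, which gives the last assertion. ∎

**Proof of Theorem A(2).** Put $z=\dim Z(G)$ if $n=0$, and $z=0$ otherwise. Riemann–Roch gives
$$\operatorname{rk}\mathcal B=(g-1)\dim G+n\dim B+z.$$

Locally on $\mathcal X$, the complex $R\Gamma(C,\pi_*\operatorname{ad}E\otimes L)$ is a two-term complex of vector bundles, of Euler characteristic $(g-1+n)\dim G$. When $n=0$, its central summand has locally free $H^0$ and $H^1$, the latter of rank $z$, so this summand imposes no equations. Thus $\mathcal H$ is locally cut out, in a stack smooth over $\mathfrak M$, with expected relative dimension $(2g-2+n)\dim G+z$.

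Adding the equations $h(\phi)=a$ presents
$$\tilde h:\mathcal H\to\mathcal B\times_{\overline{\mathcal M}}\mathfrak M$$
locally as a zero locus, in a stack smooth over the target, with expected relative dimension $\delta$.

By Corollary 2.4 and Lemma 3.1, the fibres of $\tilde h$ over the zero section have dimension at most $\delta$. The locus in $\mathcal H$ where the local fibre dimension is at most $\delta$ is open. It is stable under scaling $\phi$ and contains $\{\phi=0\}$, so it is all of $\mathcal H$.

The local equations are therefore regular sequences on fibres. Hence $\tilde h$ is flat, with local complete intersection fibres of pure dimension $\delta$. The same holds for $h$, because $\mathfrak M\to\overline{\mathcal M}$ is a flat local complete intersection of relative dimension zero.

Finally, the image of $h$ is open, is stable under scaling, and contains the zero section. So $h$ is surjective. ∎

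**Remark.** The proof for $\tilde h$ applies unchanged to all $G$-Higgs bundles on any family of twisted semistable curves with untwisted markings. In particular, it recovers the flatness of the Hitchin map on the classical Gieseker stacks of [BDP, DH].

**Proof of Theorem A(4).** Give stacks over $\mathfrak M$ the pulled-back log structure. Since $\mathfrak M\to\overline{\mathcal M}$ is log étale, log forms relative to $\overline{\mathcal M}$ are the same as forms relative to $\mathfrak M$, as in [BDP].

Let $\mathcal X^{fr}\to\mathcal X$ be the $G^n$-torsor of framings. Its tangent complex over $\mathfrak M$ is $R\Gamma(C,\pi_*\operatorname{ad}E(-\sum p_i))[1]$. By Proposition 2.2 and Serre duality for torsion-free sheaves on Gorenstein curves, the trace pairing identifies the dual complex with $R\Gamma(C,\pi_*\operatorname{ad}E\otimes L)$.

The derived total space of the latter complex is the derived stack of framed Higgs bundles. This stack is therefore $T^*(\mathcal X^{fr}/\mathfrak M)$. The differential of its Liouville form is nondegenerate by [Ca], applied on geometric fibres. Over smooth curves it is Hitchin's form. The moment map is dual to the infinitesimal change of framing, so it is the residue map.

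For $n=0$, the nilpotent cone is isotropic by Corollary 2.4 and Lemma 3.1. It has pure dimension $(g-1)\dim G$ by the preceding proof, so it is Lagrangian. ∎

## 4. Properness over singular principal bundles

We repeatedly use the following consequence of the depth formula for flat modules.

> **(E)** Let $C\to\Sigma$ be a nodal curve over an integral noetherian scheme. Let $Z\subset C$ be closed and finite over a proper closed subset of $\Sigma$. A relatively torsion-free sheaf has depth at least two along $Z$. Hence homomorphisms into it from coherent sheaves extend uniquely across $Z$.

Following Schmitt [Sc1], consider triples $(C,\mathcal F,\tau)$. Here $C$ is a stable pointed curve, $\mathcal F=\bigoplus\mathcal F_\zeta$ is a relatively torsion-free sheaf of uniform rank $\dim W$ graded by the weights $\zeta$ of $Z(G)^\circ$ on $W$, and
$$\tau:\operatorname{Sym}(\mathcal F\otimes W^*)^G\to\mathcal O_C$$
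is an algebra homomorphism.

On the smooth locus $C^{sm}$, the map $\tau$ is a section of $\operatorname{Hom}(\mathcal F,W)/\!/G$. Call it *nondegenerate* where the determinant is nonzero. There it is a reduction of $\mathcal F$ to $G$.

Let $\mathcal P$ be the stack of triples that are nondegenerate at the generic points of every fibre. It is open in a stack that is affine and of finite type over the stack of torsion-free sheaves. Indeed, $\tau$ is determined by finitely many homomorphisms into the flat sheaf $\mathcal O_C$, subject to closed conditions.

For a Gieseker bundle put $\mathcal F=\pi_*E(W)$. The counit $\pi^*\mathcal F\to E(W)$ and the $G$-structure define $\tau$. This gives a morphism $q:\mathcal X\to\mathcal P$.

**Proposition 4.1.** The morphism $q$ is proper and has finite diagonal.

*Proof.* **Finite type.** It suffices to prove quasi-compactness over each standard family. Let $\nu:\tilde C\to C$ be the fibrewise normalization. Consider the map
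$$\operatorname{Bun}_G(\mathcal C'/S)\to\operatorname{Bun}_{GL(W)}(\tilde C/S)$$
that extends the structure group, pulls back to the normalization of $\mathcal C'$, and pushes forward to $\tilde C$. Each step is of finite type: the data forgotten are, respectively, a section of an affine bundle with fibre $GL(W)/G$, gluing isomorphisms, and flags.

By the local formulas of Lemma 2.3, the composite sends a geometric point $\iota^*E$ to $\nu^*\mathcal F/\text{torsion}$. These bundles form a bounded family when the sheaves $\mathcal F$ do. Corollary 2.4 now shows that $q$ is quasi-compact.

**Reduction to smooth generic fibre.** We use [SP, Tag 0CQM]. A separated finite type morphism to a locally noetherian stack is proper if it satisfies the existence criterion for discrete valuation rings whose generic point lies in a given dense open substack of the source. We apply this first to the diagonal of $q$, which is affine, and then to $q$.

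So let $R$ be a trait and $(C,\mathcal F,\tau)\in\mathcal P(R)$. Assume that $C_K$ is smooth and that the generic fibre comes from a $G$-bundle $E_K$. We must show that a lift to $\mathcal X$ exists after a finite extension, and that the identity of $E_K$ extends to an isomorphism between any two lifts.

On the regular scheme $C^{sm}$, the map $\tau$ is nondegenerate in codimension one, hence everywhere. It defines a $G$-bundle $E^\circ$ on $C^{sm}$. By (E), every Gieseker extension of $E^\circ$ has image $(\mathcal F,\tau)$.

A lift of $\operatorname{Spec}R\to\overline{\mathcal M}$ to $\mathfrak M$ is a choice, at each node $xy=\varpi^b$, of integers $a_i\ge0$ with $\sum m_ia_i=b$. By formal gluing, we may treat each node separately.

**The invariant of a node.** As in [F2], the punctured spectrum of $O$ is the quotient by $\mu_b$ of the punctured spectrum of the regular ring $R[[u,w]]/(uw-\varpi)$. Bundles extend uniquely over the puncture of this regular surface, because vector bundles do and $GL(V)/G$ is affine. The extended equivariant bundles are classified by their isotropy $\mu_b\to G$, which is conjugate into $T$.

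So the restriction of $E^\circ$ to the punctured spectrum is classified by a point
$$p\in\tfrac1b\Lambda\quad\text{modulo }\Gamma.$$
This point is unchanged by finite extensions of $R$. For $E_\sigma$ with parameters $(a_j)$, it is given by (1).

**Existence.** The point $p$ lies in the interior of a unique simplex $\sigma$, say $p=\sum\theta_jv_j$ in barycentric coordinates. After a ramified extension, the numbers $a_j=b\theta_j/m_j$ are positive integers. With these parameters, $E_\sigma$ and $E^\circ$ are isomorphic on the punctured spectrum. Gluing them gives a lift.

**Uniqueness.** By (1), the class of $p$ determines both the type and the integers $a_i$ of any lift. So two lifts live on the same curve $\mathcal C$ and are both locally isomorphic to $E_\sigma$. They differ by an automorphism of $E_\sigma$ over the punctured spectrum. This automorphism extends over the regular twisted curve, and hence over $\mathcal N$ by Lemma 2.3. ∎

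Let $\mathcal Q$ classify a point of $\mathcal P$, a section $\phi$ of $\mathcal F\otimes L$, and a point $a\in\mathcal B$ over $C$. It is affine and of finite type over $\mathcal P$. Since $\mathfrak g$ is a summand of $W$, the stack $\mathcal H$ is closed in $\mathcal X\times_{\mathcal P}\mathcal Q$. It is defined there by the vanishing of the complementary component of $\phi$ and by $a=h(\phi)$. Therefore
$$q_{\mathcal H}:\mathcal H\to\mathcal Q\quad\text{is proper, with finite diagonal.}\tag{2}$$

**Proof of Theorem A(3).** Let $(C,a)\in\mathcal B(R)$ for a trait $R$, and let $(\mathcal C_K,E,\phi)$ lift its generic point. The curve $C_K$ may be singular. We freely make finite extensions of $K$, so we may assume that its components are geometrically integral.

We first extend $(E,\phi)$ over each generic point of the special fibre; compare [F1]. Let $\mathcal O$ be the local ring at such a point and $F$ its fraction field. Trivialize $L$ over $\mathcal O$. By Steinberg's theorem we may trivialize $E$ over $F$. Then $\phi\in\mathfrak g(F)$ has integral invariants, and we must conjugate it into $\mathfrak g(\mathcal O)$.

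The Kostant section gives $X\in\mathfrak g(\mathcal O)$ with the same invariants. Jacobson–Morozov, applied in the centralizer of $X_s$, gives a parabolic subalgebra over $F$ containing $X$, with $X_n$ in its nilradical. Flag varieties are proper, so conjugation by $G(\mathcal O)$ makes this parabolic standard. The Levi projection $X'$ of $X$ is then integral and semisimple, with the same invariants.

The transporter from $\phi_s$ to $X'$ is a torsor under the connected group $Z_G(X')$. By Steinberg's theorem we may therefore assume $\phi_s=X'$. A Jacobson–Morozov cocharacter of $Z_G(X')$ multiplies $\phi_n$ by an arbitrarily high power of $\varpi$. This makes $\phi$ integral.

Thus $(\mathcal F,\tau,\phi)$ extends from $C_K$ to the complement $j:U\hookrightarrow C$ of finitely many closed points. The sheaf $j_*\mathcal F$ is coherent and $R$-flat, and has depth two at those points. It is therefore relatively torsion-free. By (E), $\tau$ and $\phi$ extend too. We obtain a point of $\mathcal Q(R)$, and (2) lifts it to $\mathcal H$ after a finite extension. ∎

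## 5. A relatively ample divisor

Locally on $\mathfrak M$, each node $e$ and each $i\in I$ give a smooth divisor $D_{e,i}=\{s_{e,i}=0\}$. Write $\psi(i)$ for the value of $\psi$ on the orbit $i$. The divisor
$$D=\sum_{e,i}m_i\psi(i)D_{e,i}$$
is globally defined. We also write $D$ for its pullback to $\mathcal X$.

**Proposition 5.1.** The line bundle $\mathcal O(D)$ is $q$-ample: a power descends to a relatively ample line bundle on the relative coarse space.

*Proof.* The sheaf $\pi_*E(W)$ is an algebra. The projection of $V$ to its trivial line gives an idempotent $\mathsf p$ in it, and $\pi_*E(W)\,\mathsf p=\pi_*E(V)$. Let $\mathcal P'\to\mathcal P$ be the affine finite type morphism classifying an algebra structure and an idempotent $\mathsf p$ on $\mathcal F$. Then $q$ lifts to a proper map $\mathcal X\to\mathcal P'$, and it suffices to prove ampleness on its closed fibres.

Let $A$ be the completed local ring of a smooth chart of $\mathcal P'$ at a $k$-point of the image. Let $Z$ be the closed fibre of $\mathcal X_A$. It is a proper Deligne–Mumford stack. At each $z\in Z(k)$, the completed local ring $A_z$ of $\mathcal X_A$ is regular, and the nonunit $s_{e,i}$ form part of a regular system of parameters.

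By the Nakai–Moishezon criterion [Ko, Theorem 3.11] and induction on dimension, it suffices to prove the following. On each integral closed $Y\subset Z$ of positive dimension, some positive power of $\mathcal O(D)$ has a nonzero section with a zero.

**Step 1: the types on $Y$ lie in one cell.** Fix a node $e$, which we omit from the notation. Let $\sigma$ represent the generic type on $Y$, and let $c$ be the cell containing $\sigma^\circ$. At $z\in Y(k)$, represent the type by a simplex $\sigma_z$ having $\sigma$ as a face.

The number of weights of $W$ integral on $\sigma_z$, counted with multiplicity, is the rank of the free part of $\mathcal F\otimes_Ak$ at the node. It is independent of $z$. So the same walls contain $\sigma$ and $\sigma_z$, and hence $\sigma_z^\circ\subset c$.

**Step 2: affine functions give principal divisors.** We claim that for every rational affine function $\ell$ on $c$, there are $N>0$ and a rational function on $\mathcal X_A$ whose divisor near each $z\in Y(k)$ is
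$$N\sum_{v_j\in\sigma_z}m_j\ell(v_j)D_j.\tag{3}$$

By Lemma 2.1, a weight basis of $V$ gives orthogonal idempotents $\epsilon_a$, with sum $1$, in the completed stalk of $\mathcal F\otimes_Ak$. They lift to the completed stalk $\hat{\mathcal F}$, and split $\hat{\mathcal F}\mathsf p$ into relatively torsion-free modules of rank one. By Faltings' description [F2, §3], each such module is free or has the form $M(\alpha_a,\beta_a)$, with $\alpha_a,\beta_a\in\mathfrak m_A$.

The ideal $(\alpha)$ is an invariant of $M(\alpha,\beta)$. To see this, take an isomorphism $M(\alpha,\beta)\to M(\alpha',\beta')$. Let $u_\pm$ be the constant coefficient of $e'_\pm$ in the image of $e_\pm$. Both are units, as one sees on the closed fibre. The relation $ye_+=\alpha e_-$ then gives $u_+\alpha'=u_-\alpha$.

Over $A_z$ we have a second decomposition of the same module, given by Lemma 2.1(b). All summands are torsion-free of rank one over the complete local domain $A_z[[x,y]]/(xy-t)$, so they are indecomposable. By Krull–Schmidt, the ideals $\alpha_aA_z$ are, in some order, the ideals $(s^{\{\xi\}})$. Here $\xi$ runs through the weights of $V$ that are nonintegral on $c$.

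The function $\{\xi\}$ attached to $\alpha_a$ does not depend on $z$. Indeed, for $v_j\in\sigma$ the connected stack $Y$ lies in one component of the regular divisor $D_j$. So the order of $\alpha_a$ along $D_j$ is the same at every $z$, and this determines $\{\xi\}$ on $\sigma$. Two such fractional parts that agree on $\sigma$ agree on $c$, since differences of weights of $V$ belong to $\Phi$.

Thus $\alpha_a$ realizes (3) for $\ell=\{\xi\}$, and $t$ realizes it for $\ell=1$. These functions span the affine functions on $c$, because $V$ is faithful. This proves the claim.

**Step 3: a section.** At each node choose $\ell$ as in (C) for $\sigma\subset\bar c$. Subtract the divisors (3) from $ND$, using a common $N$. The result is effective near $Y$. It passes through $z$ exactly when $\sigma_z\ne\sigma$ at some node. So we have the required section, unless all types are constant on $Y$.

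**Step 4: the types are not constant.** Suppose that they are. Choose a smooth connected projective curve $Y'\to Y$ that is nonconstant on coarse spaces.

Apply Step 2 to functions $\ell$ that are nonzero at only one vertex of $\sigma$. It shows that every $\mathcal O(D_{e,j})$ is torsion on $Y'$. The map to the fibre of $\mathfrak M$ over $C$ factors through $\prod_eBH_{J_e}$, and these are its associated line bundles. After a finite cover of $Y'$, this map is therefore constant.

We now have a family $E_y$, for $y\in Y'$, of Gieseker bundles of one type on a fixed $\mathcal C$. Their images $(\mathcal F,\tau)$ are identified. In particular, they all restrict to a fixed bundle $E^\circ$ on $C^{sm}$.

Pull $E_y(V)$ back to the normalization of the twisted curve $\mathcal C'$. At a branch with coordinate $u$, this extension of $E^\circ(V)$ is determined by the lattices
$$(u^i\,\iota^*E_y(V))^{\mu_b}\subset E^\circ(V)\otimes k((x)),\qquad 0\le i<b.$$
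These lattices are stable under the fixed idempotents $\epsilon_a$, which split the ambient space into lines. Such lattices form a discrete subset of the affine Grassmannian, so they are independent of $y$.

The family is thus constant on the normalization. Its gluing isomorphisms at the nodes give a map from $Y'$ to an affine variety, so they are constant too.

Hence the identity of $E^\circ$ extends to isomorphisms $\iota^*E_y(V)\cong\iota^*E_{y'}(V)$. These respect the $G$-structures, since $C^{sm}$ is dense in the reduced curve $\mathcal C'$. By Corollary 2.4, all $y$ give the same point of $Z$. This is a contradiction. ∎

## 6. The moduli space

Fix $d$, and let $\mathcal S\subset\mathcal Q$ be the scheme-theoretic image of $\mathcal H_d$. By (2), the map $\mathcal H_d\to\mathcal S$ is surjective. So $\mathcal S\to\mathcal B$ is complete, and at every point of $\mathcal S$ the map $\tau$ is nondegenerate on all of $C^{sm}$.

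All constructions below commute with étale base change. We therefore replace $\mathcal B$ by an affine étale chart.

### 6.1. The criterion

For a sheaf $F$ on a stable curve put $r(F)=\chi(F\otimes L)-\chi(F)$. The ratios $\rho_\zeta=\chi(\mathcal F_\zeta)/r(\mathcal F_\zeta)$ depend only on $d$. For a $\zeta$-graded sheaf put
$$\Delta(F)=\sum_\zeta\big(\chi(F_\zeta)-\rho_\zeta\, r(F_\zeta)\big).$$
Thus $\Delta(\mathcal F)=0$.

A $\mathbb G_m$-action on a point of $\mathcal S$ gives a grading $\mathcal F=\bigoplus_w\mathcal F^w$. Define
$$\operatorname{wt}=\sum_w w\,\Delta(\mathcal F^w),\qquad \|\cdot\|^2=\sum_w w^2\,r(\mathcal F^w).$$
The first is the weight of a rational combination of determinant of cohomology line bundles. The second is a rational quadratic norm on graded points.

A *filtration* of a point $z$ is a map $f:\Theta\to\mathcal S$ with $f(1)=z$. Its weight and norm are those of $f(0)$. We choose signs so that $f$ gives a decreasing filtration $\mathcal F^{\ge w}$, with $\operatorname{gr}^w\mathcal F$ in degree $w$. A point is *semistable* if all its filtrations have $\operatorname{wt}\le0$.

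We use Halpern-Leistner's theorem [HL, Theorem B], which builds on [AHH], in the form given in [HHJ, §2]; see also [GHZ]. It concerns a stack that is locally of finite type, has affine diagonal, and is complete over a noetherian base of characteristic zero. **Its semistable locus is open and has a good moduli space proper over the base**, provided the following three conditions hold.

* **Strict monotonicity.** Let $R$ be a complete discrete valuation ring. Let $Y$ be $\operatorname{Spec}R[t]$ or $\operatorname{Spec}R[s,t]/(st-\varpi)$, with its standard $\mathbb G_m$-action and closed fixed point $0$. Every map from $[(Y\setminus0)/\mathbb G_m]$ extends to $[\Sigma/\mathbb G_m]$, for an integral equivariant proper modification $\Sigma\to Y$ that is an isomorphism away from $0$. For every nonfixed geometric point $z$ of the fibre $\Sigma_0$, the value of $\operatorname{wt}/\|\cdot\|$ at $z_\infty=\lim_{t\to\infty}tz$ is strictly larger than at $z_0=\lim_{t\to0}tz$.
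* **HN boundedness.** For points in a bounded set, every filtration of positive weight can be replaced by one whose value of $\operatorname{wt}/\|\cdot\|$ is at least as large and whose associated graded point lies in a fixed bounded set.
* **Boundedness.** The semistable points form a bounded set.

### 6.2. Monotonicity

The following argument adapts the Quot scheme method of [HHJ].

**Lemma 6.1.** Strict monotonicity holds on $\mathcal S$.

*Proof.* The map to the affine base factors through $\operatorname{Spec}R$, so the curve extends to $C_Y$. Push $\mathcal F$ forward from $C_{Y\setminus0}$ to a coherent sheaf $\mathcal F'$ on $C_Y$. It is reflexive on the regular scheme $C_Y^{sm}$.

Let $U\subset C_Y^{sm}$ be its locally free locus. This contains the smooth locus over $Y\setminus0$ and the generic points of $C_0$. By Hartogs' theorem, $\tau$ and $\phi$ extend over $U$. The extension of $\tau$ is nondegenerate, since its determinant has no zero in codimension one.

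For $N\gg0$, choose homogeneous generating sections of $(\mathcal F')^\vee\otimes L^N$. They give an equivariant, $\zeta$-graded map $\mathcal F'\to\mathcal E$ to a vector bundle, which is a subbundle inclusion on $U$. Over $Y\setminus0$ it is injective on fibres, so it defines a section of the relative Quot scheme of $\mathcal E$. Let $\Sigma$ be the closure of this section.

The universal kernel on $C_\Sigma$ is relatively torsion-free. It agrees with $\mathcal F'$ on $U\times_Y\Sigma$, because two flat quotients that agree over a dense open subset of $\Sigma$ are equal. By (E), $\tau$ and $\phi$ extend over $C_\Sigma$. The resulting map to $\mathcal Q$ lands in the closed substack $\mathcal S$, since $\Sigma$ is integral.

For $z\in\Sigma_0$, the subsheaves $\mathcal F_z\subset\mathcal E_0=\bigoplus\mathcal E_0^w$ all have the same graded generic fibres. So the numbers $r(\mathcal F^w)$, and hence the norms, agree at $z_0$ and $z_\infty$.

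The sheaves at these two limits are the associated graded sheaves of $\mathcal F_z\cap\mathcal E_0^{\ge w}$ and of $\mathcal F_z\cap\mathcal E_0^{\le w}$, respectively. Summation by parts gives
$$\operatorname{wt}(z_\infty)-\operatorname{wt}(z_0)=\sum_w\operatorname{length}\frac{\mathcal F_z}{(\mathcal F_z\cap\mathcal E_0^{<w})\oplus(\mathcal F_z\cap\mathcal E_0^{\ge w})}.$$
This is positive unless $\mathcal F_z$ is graded, that is, unless $z$ is fixed. For nonfixed $z$ the common norm is nonzero, since otherwise $\mathcal F_z\subset\mathcal E_0^0$. ∎

### 6.3. Filtrations and their weights

Choose representatives for the finitely many types $\sigma$, and trivialize each $E_\sigma$ on the two punctured branches of the node. Given a geometric point of $\mathcal S$, choose a preimage in $\mathcal H_d$ and local isomorphisms with these models.

This extends $E|_{C^{sm}}$ to a $G$-bundle $\tilde E$ on the normalization $\nu:\coprod_vC_v\to C$. If $P$ is the preimage of the nodes, then
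$$\nu_*\big(\tilde E(W)(-N_0P)\big)\subset\mathcal F\subset\nu_*\big(\tilde E(W)(N_0P)\big)\tag{4}$$
for a constant $N_0$ independent of the point.

A filtration of the point gives a $G$-bundle on $\Theta$ over the function field of each $C_v$. This amounts to a dominant cocharacter $\lambda_v$ and a reduction to the parabolic $P_{\lambda_v}$. The Higgs field lies generically in the corresponding parabolic subalgebra. The subsheaves $\mathcal F^{\ge w}$ are saturated, so they are determined by these generic data.

Conversely, any such collection of reductions defines saturated subsheaves $\mathcal F^{\ge w}$. Their Rees sheaf is relatively torsion-free, and $\tau$ and $\phi$ extend over it by (E). The resulting map $\Theta\to\mathcal Q$ lands in the closed substack $\mathcal S$. Thus these collections are exactly the filtrations.

Equip $\Lambda_{\mathbb R}$ with the Weyl-invariant inner product
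$$(a,b)=\sum_\xi\xi(a)\xi(b),$$
summing over the weights of $W$ with multiplicity. Then $\|\lambda\|^2=\sum_v\deg(L|_{C_v})\,(\lambda_v,\lambda_v)$.

Every parabolic reduction can be refined to a Borel reduction. Fix Borel reductions of $\tilde E$, of degrees $d_v\in\Lambda$. Every real dominant $\lambda=(\lambda_v)$ now defines saturated subsheaves $\mathcal F^{\ge w}$, whether or not it is compatible with $\phi$, and a weight
$$\operatorname{wt}(\lambda)=\int_{\mathbb R}\Delta(\mathcal F^{\ge w})\,dw.$$

**Lemma 6.2.** The function $\operatorname{wt}(\lambda)-\sum_v(\lambda_v,d_v)$ is Lipschitz on the dominant cone, with a constant independent of the point and of the Borel reductions.

*Proof.* Since $\tilde E(W)$ has degree zero on each component,
$$\sum_v(\lambda_v,d_v)=\int_{\mathbb R}\deg\tilde E(W)^{\ge w}\,dw.\tag{5}$$
By (4), the difference $\Delta(\mathcal F^{\ge w})-\deg\tilde E(W)^{\ge w}$ is uniformly bounded. Its values for $\lambda$ and $\lambda'$ agree unless $w$ lies between $\xi(\lambda_v)$ and $\xi(\lambda'_v)$ for some $\xi$ and $v$. The total length of these intervals is at most a constant times $\|\lambda-\lambda'\|$. ∎

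Let $\gamma_\alpha$ be the fundamental coweights in the span of the coroots. They are orthogonal to the central cocharacters and have nonnegative inner products with each other. A dominant cocharacter has the form
$$\lambda_v=z_v+\sum_\alpha c_{v,\alpha}\gamma_\alpha,\qquad z_v\text{ central},\quad c_{v,\alpha}\ge0.$$
Rational cocharacters can always be rescaled to integral ones.

**Lemma 6.3.** HN boundedness holds on $\mathcal S$.

*Proof.* On a bounded set of points, (4) bounds the degrees of subbundles of $\tilde E(W)$ from above. By (5), the numbers $(\gamma_\alpha,d_v)$ are bounded above and the central components of the $d_v$ are bounded.

Take a filtration $\lambda$ of positive weight. By Lemma 6.2 there is a uniform constant $c_0$ with the following property: if $(\gamma_\alpha,d_v)<-c_0$, then replacing $c_{v,\alpha}$ by zero does not decrease the weight. This replacement does not increase the norm. It enlarges the parabolic, so it preserves compatibility with $\phi$.

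We may therefore assume that $(\gamma_\alpha,d_v)$ is bounded on both sides whenever $c_{v,\alpha}>0$. These $\gamma_\alpha$, together with the central cocharacters, span the rational characters of $P_{\lambda_v}$ under our inner product. The determinants of the subspaces $W^{\ge w}$ are characters of $P_{\lambda_v}$ drawn from a finite set. Hence the degrees of $\tilde E(W)^{\ge w}$ are bounded.

By (4), the subsheaves $\mathcal F^{\ge w}$ have finitely many Hilbert polynomials. They lie in finitely many relative Quot schemes, so the sheaves $\operatorname{gr}\mathcal F$ form a bounded family. This suffices, because $\mathcal S$ is of finite type over the stack of sheaves. ∎

**Lemma 6.4.** The semistable points of $\mathcal S$ are bounded.

*Proof.* Let $\mu_v\in\Lambda_{\mathbb Q}$ be the dominant slope of the Harder–Narasimhan reduction of $\tilde E|_{C_v}$ [Be]. In characteristic zero, the Harder–Narasimhan slopes of associated vector bundles are the values of the weights on $\mu_v$ [RR]. Choose a Borel refinement of this reduction. Then $d_v$ and $\mu_v$ have the same central component, and $(\gamma_\alpha,d_v)=(\gamma_\alpha,\mu_v)$ whenever $\alpha(\mu_v)>0$.

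Central cocharacters of either sign, placed on a single component, always define filtrations. Semistability and Lemma 6.2 therefore bound the central component of $\mu_v$.

By (4), $\phi|_{C_v}$ is a section of $\operatorname{ad}\tilde E$ twisted by a line bundle of degree at most a uniform constant $N_1\geq0$. Suppose that $\alpha(\mu_v)>N_1$ for a simple root $\alpha$. The bundle associated with $\mathfrak g/\operatorname{Lie}P_{\gamma_\alpha}$ has all slopes at most $-\alpha(\mu_v)$, so the image of $\phi$ in its twist vanishes. Hence $\gamma_\alpha$, placed on $C_v$ alone, defines a filtration.

Semistability and Lemma 6.2 now bound $(\gamma_\alpha,\mu_v)$ from above. Since
$$(\gamma_\alpha,\mu_v)\ge\alpha(\mu_v)(\gamma_\alpha,\gamma_\alpha),$$
the number $\alpha(\mu_v)$ is bounded.

Thus all $\mu_v$ are bounded. By (4), the maximal slope of $\mathcal F$ is bounded. Its Hilbert polynomial is fixed, so these sheaves form a bounded family [Si, Theorem 1.1]. ∎

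### 6.4. Proof of Theorem B

By Lemmas 6.1, 6.3 and 6.4, the semistable locus $\mathcal S^{ss}$ is open and has a good moduli space $M'$ proper over $\mathcal B$. Let $\mathcal H'\subset\mathcal H_d$ be its preimage, and let $f:\mathcal H'\to M'$ be the induced map.

By (2) and Proposition 5.1, the relative coarse space of $\mathcal H'\to\mathcal S^{ss}$ is projective, polarized by a power of $\mathcal O(D)$. We apply relative geometric invariant theory [Al]. Pushforward to a good moduli space preserves coherence and finite generation of algebras, so
$$M_d=\operatorname{Proj}_{M'}\bigoplus_{N\ge0}f_*\mathcal O(ND)$$
is projective over $M'$.

Define $\mathcal H_d^{ss}\subset\mathcal H'$ as the locus where some section of positive degree, defined étale locally on $M'$, does not vanish. Over an affine chart of $M'$, the nonvanishing locus of such a section is cohomologically affine. Its ring of functions is that of the corresponding affine chart of $M_d$. Hence $\mathcal H_d^{ss}\to M_d$ is a good moduli space.

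The map $M_d\to\mathcal B$ is proper by construction. It is flat by Theorem A(2), because a good moduli space of a flat stack is flat [Al, Theorem 4.16].

Over smooth curves $\mathcal O(D)$ is trivial, so the second step removes no points. There the weight is exactly $(\lambda,d_B-d_B^{\,\mathrm{cent}})$, where $d_B$ is the degree of a Borel refinement and $d_B^{\,\mathrm{cent}}$ is its central component. So semistability says that $\deg\operatorname{ad}E_P\le0$ for every maximal parabolic reduction compatible with $\phi$. This is the usual condition, and part (1) follows.

Finally, $\mathcal X\cap\mathcal H_d^{ss}$ is closed in $\mathcal H_d^{ss}$ and lies over the zero section of $\mathcal B$. Its good moduli space is closed in $M_d$, hence proper over $\overline{\mathcal M}$. The same stack is open in $\mathcal X$, so it is smooth over $k$ and flat over $\overline{\mathcal M}$. Its good moduli space is therefore flat as well. This proves part (2). ∎
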